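# C⁰-limits of Legendrians in higher dimensions: the complement is rigid, the knot type is not

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dimitroglou Rizell and Sullivan proved that if a contact homeomorphism of a 3-manifold takes a Legendrian knot to a smooth knot, then a smooth contactomorphism does so too. In higher dimensions this has been open. We prove that in every dimension the two complements are contactomorphic, even when the image is not smooth. We then show that the full statement is false: for infinitely many $n$, a contact homeomorphism of $S^{2n+1}$ takes the standard Legendrian sphere to a smooth Legendrian that is not its image under any contactomorphism.

## 1. Introduction

Contact manifolds are cooriented and without boundary. A *contact homeomorphism* is a homeomorphism $\varphi$ that is a limit of contactomorphisms $\varphi_k$, uniformly on compact sets. The inverses then converge too. Let $\Lambda$ be a closed Legendrian in $(M^{2n+1},\xi)$.

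### Known results

For $n=1$, Dimitroglou Rizell and Sullivan [DRS1, Theorem D] proved that if $\varphi(\Lambda)$ is smooth, then

1. $\varphi(\Lambda)$ is Legendrian, and
2. some contactomorphism of $M$ maps $\Lambda$ onto $\varphi(\Lambda)$.

They obtain (2) by showing that $\varphi_k(\Lambda)$ is Legendrian isotopic to $\varphi(\Lambda)$ for large $k$.

After partial results in [RZ, Us, Na, St], they proved (1) in all dimensions, for $\varphi_k$ supported in a fixed compact set [DRS2]. In cosphere bundles, Asano, Ike, Kuo and Li [AIKL] extended (1) to coisotropic submanifolds. For $\varphi_k$ isotopic to the identity, they also showed that the Maslov data and the sheaf category of $\Lambda$ are preserved. Both papers record that (2) is unknown for $n>1$ ([DRS2, §2.1], [AIKL, §1.2]).

### New results

Statement (2) holds for the complements in every dimension, with no assumption on the image.

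**Theorem A.** *Let $\varphi=\lim\varphi_k$ be a contact homeomorphism of any contact manifold $M$. Let $\Lambda$ be a closed Legendrian and $O$ a neighbourhood of $\Lambda$. For all large $k$ there is a smooth contactomorphism*
$$M\setminus\Lambda\longrightarrow M\setminus\varphi(\Lambda)$$
*that equals $\varphi_k$ outside $O$. The set $\varphi(\Lambda)$ need not be smooth.*

The passage to complements is necessary, because (2) itself is false. Let $\Lambda_0=S^{2n+1}\cap\mathbb R^{n+1}$ be the standard Legendrian sphere.

**Theorem B.** *Let $j\ge0$. For at least one $n\in\{492+72j,\ 493+72j\}$ there is a contact homeomorphism $\varphi$ of the standard $S^{2n+1}$ such that $\varphi(\Lambda_0)$ is a smooth Legendrian, but no contactomorphism of $S^{2n+1}$ maps $\Lambda_0$ onto $\varphi(\Lambda_0)$.*

*Moreover, $\varphi$ is a smooth contactomorphism away from one point. The approximating contactomorphisms are contact isotopic to the identity and have uniformly bounded conformal factors.*

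The isotopy statement fails in every large dimension.

**Theorem C.** *For every $n\ge497$ there are a closed connected $n$-manifold $Q$ and a contact homeomorphism of $J^1Q$ taking the zero section to a smooth Legendrian that is not Legendrian isotopic to the zero section. This homeomorphism is a uniform limit of time-one maps of contact isotopies supported in a fixed compact set.*

The proof of Theorem B does not determine which dimension in each pair occurs. Statement (2) remains open for small $n\ge2$.

### Method and credit

Theorem A adapts the back-and-forth proof of uniqueness of open regular neighbourhoods [Si].

For Theorems B and C, Mazur's swindle [Ma] shows that a Legendrian obtained by spinning a loop is unknotted by a contact homeomorphism (§3). We build such Legendrians from families of discs (§6). If they were smoothly unknotted, the stabilized disc bundle would carry a function with one critical point on each fibre. We exclude this using the 37-torsion of $K_{62}(\mathbb Z)$ (§§4–5).

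The use of generating functions together with $h$-cobordism theory goes back to Eliashberg and Gromov [EG]; see also [AIS]. Lemma 5.1 is modelled on Kragh's description of functions with one critical point [Kr]. The auxiliary sphere of linear terms in §6 is adapted from [OAI]. Raising degrees by periodicity is in the spirit of [CS]. The main new point is to place the auxiliary sphere inside a Euclidean chart, where the swindle applies, and to keep the obstruction nonzero by twisting its framing. No theorem from these papers is used. The homotopy-theoretic results we do use are stated in §4.

## 2. Proof of Theorem A

Identify a neighbourhood of $\Lambda$ with a neighbourhood of the zero section in $(J^1\Lambda,\,dz-y\,dx)$. Put $U_r=\{|y|^2+z^2<r^2\}$. After rescaling, $\overline U_5\subset O$. Cutting off the Hamiltonian of the contact flow $(x,e^{-t}y,e^{-t}z)$ gives:

$(*)$ For $0<a<b<c\le5$, there is a contactomorphism with compact support in $U_c\setminus\Lambda$ that maps $\overline U_b$ into $U_a$.

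Fix $\tau$ as in $(*)$ with $\tau(\overline U_4)\subset U_1$. Put $\psi=\varphi_k^{-1}\varphi$, $\psi_i=\varphi_k^{-1}\varphi_i$ and $K=\psi(\Lambda)$. For all large $k$,
$$K\subset U_1\setminus\operatorname{supp}\tau,\qquad \psi^{-1}(\overline U_1)\subset U_2,\qquad \psi(\overline U_3)\subset U_4 .$$

**Claim.** Let $X$ be $\Lambda$ or $K$, and let $N$ be an open neighbourhood of $X$. There is a contactomorphism with compact support in $U_4\setminus X$ that maps $\overline U_1$ into $N$.

For $\Lambda$ this is $(*)$. For $K$, choose $a<2$ with $\psi(\overline U_a)\subset N$, and take $g$ from $(*)$ for the triple $(a,2,3)$. Since $\psi_i^{\pm1}\to\psi^{\pm1}$, the map $\psi_i g\psi_i^{-1}$ works for large $i$. This proves the claim.

We now define contactomorphisms $a_j$ fixing $\Lambda$ pointwise and $b_j$ fixing $K$ pointwise, starting from $a_0=b_0=\mathrm{id}$. By the claim, choose $g_j$ supported in $U_4\setminus\Lambda$ and $h_j$ supported in $U_4\setminus K$ so that $a_jg_j(\overline U_1)$ lies within $2^{-j}$ of $\Lambda$ and $b_jh_j(\overline U_1)$ lies within $2^{-j}$ of $K$. Set
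$$a_{j+1}=a_jg_j\tau,\qquad b_{j+1}=b_jh_j\tau .$$
Then $a_{j+1}(\overline U_4)\subset a_jg_j(U_1)\subset a_j(U_4)$. So the compact sets $a_j(\overline U_4)$ decrease to $\Lambda$. Likewise the sets $b_j(\overline U_4)$ decrease to $K$.

The contactomorphism $b_ja_j^{-1}$ maps $M\setminus a_j(\overline U_4)$ onto $M\setminus b_j(\overline U_4)$. On this domain it agrees with
$$b_{j+1}a_{j+1}^{-1}=b_jh_jg_j^{-1}a_j^{-1},$$
because $g_j$ and $h_j$ are supported in $U_4$. These maps therefore combine to a contactomorphism $M\setminus\Lambda\to M\setminus K$ equal to the identity outside $U_4$. Compose it with $\varphi_k$. ∎

## 3. Spun Legendrians and the swindle

Write $Z$ for the zero section of any jet space $J^1B$. A properly embedded Legendrian in $J^1B$ is *long* if it agrees with $Z$ outside a compact set. It is *trivial* if it is the image of $Z$ under a compactly supported contact isotopy.

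A smooth family $(L_t)_{t\in T}$ of Legendrians in $J^1B$ has a *trace*. This is the unique Legendrian in $J^1(T\times B)=T^*T\times J^1B$ that projects diffeomorphically onto $\{(t,l):l\in L_t\}$. A long Legendrian in $J^1\mathbb R^d$ is *spun* if it is the trace of a family $(L_t)_{t\in\mathbb R}$ in $J^1\mathbb R^{d-1}$. Such a family is a loop of long Legendrians based at $Z$.

**Lemma 3.1.** *Let $X$ be a manifold. Let $L\subset J^1(X\times\mathbb R^d)$ be a long Legendrian that is the trace of a family in $J^1\mathbb R^{d-1}$ parametrized by $X\times\mathbb R$. Then $L=\varphi(Z)$ for a homeomorphism $\varphi$ that is a uniform limit of time-one maps $\varphi_k$ of contact isotopies supported in a fixed compact set.*

*If $X$ is a point, then $\varphi$ is a smooth contactomorphism away from one point, and the conformal factors of the $\varphi_k$ are uniformly bounded.*

*Proof.* Let $(\sigma,\sigma^*)$ denote points of $T^*X$, and let $t$ be the first coordinate of $\mathbb R^d$. The dilations
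$$\lambda_s(\sigma,\sigma^*,x,y,z)=(\sigma,s^2\sigma^*,sx,sy,s^2z)$$
are contactomorphisms preserving $Z$. Put $\lambda=\lambda_{1/4}$.

After an affine change of $t$, the Legendrian $L$ differs from $Z$ only over a compact part of $2<t<4$. Let $\bar L$ be the trace of the reversed loops, placed over $1<t<2$. Write $+$ for the juxtaposition of Legendrians that differ from $Z$ over disjoint $t$-intervals.

A loop followed by its reverse contracts canonically. Taking traces in $t$ gives, for each $\sigma$, an isotopy of long Legendrians in $J^1\mathbb R^d$ starting at $Z$. By isotopy extension, these isotopies are generated by contact Hamiltonians $H_s(\sigma,\cdot)$ that are smooth in $\sigma$ and compactly supported in $X\times\{1<t<4\}$.

Regard $H_s$ as a Hamiltonian on $T^*X\times J^1\mathbb R^d$ independent of $\sigma^*$. Its flow fixes $\sigma$, covers the flows of $H_s(\sigma,\cdot)$, and is affine in $\sigma^*$. By uniqueness of traces it carries $Z$ to $\bar L+L$. Along this Legendrian isotopy, $|\sigma^*|\le R$ for some $R$.

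Choose a compactly supported function $\rho$ equal to $1$ on $[0,R+1]$. For $i\ge0$, let $f_i$ be the time-one map of
$$\rho(4^i|\sigma^*|)\cdot16^{-i}\,H_s\circ\lambda^{-i}.$$
Then $f_i(Z)=\lambda^i(\bar L+L)$. The support of $f_i$ lies over $4^{-i}<t<4^{1-i}$, within distance $O(4^{-i})$ of a fixed compact subset of $X\times\{0\}$. The speed in the $X$-direction is the norm of the $\sigma^*$-derivative of the Hamiltonian, which is $O(4^{-i})$. So $f_i$ moves points by $O(4^{-i})$.

The loops defining $\lambda L+\bar L$ also contract canonically, after the dilation of $J^1\mathbb R^{d-1}$ is undone through dilations. The same construction gives maps $g_i$ with the same estimates, supported over $\frac12 4^{-i}<t<2\cdot4^{-i}$, with $g_i(Z)=\lambda^i(\lambda L+\bar L)$.

The $f_i$ have disjoint supports, and so do the $g_i$. Hence the products $f=\prod f_i$ and $g=\prod g_i$ converge uniformly, as do their inverses, and they are homeomorphisms. We have
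$$f(Z)=L+\bar L+\lambda L+\lambda\bar L+\cdots=g(L).$$
Take $\varphi=g^{-1}f$, and use the partial products to define $\varphi_k$.

If $X$ is a point, the supports accumulate only at the origin. Also $f_i=\lambda^if_0\lambda^{-i}$ and $g_i=\lambda^ig_0\lambda^{-i}$, so the ranges of their conformal factors do not depend on $i$. ∎

The Cayley transform identifies $(S^{2n+1}\setminus\{\infty\},\Lambda_0\setminus\{\infty\})$ with $(J^1\mathbb R^n,Z)$, where $\infty\in\Lambda_0$. A long Legendrian $L$ thus closes up to a smooth Legendrian $\hat L=L\cup\{\infty\}$.

**Lemma 3.2.** *If a contactomorphism $\Phi$ of $S^{2n+1}$ maps $\hat L$ onto $\Lambda_0$, then $L$ is trivial.*

*Proof.* Near $\infty$ we have $\hat L=\Lambda_0$. Compose $\Phi$, as needed, with complex conjugation and an element of $O(n+1)$. We may then assume that it fixes $\infty$ and preserves both the coorientation and the orientation of $T_\infty\Lambda_0$.

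Take a Darboux chart centred at $\infty$ in which $\Lambda_0$ is $Z$. Since $d\Phi_0$ preserves $\{dz=0\}$, the germs $\lambda_s^{-1}\Phi\lambda_s$ extend smoothly to $s=0$. The limit has the form
$$(x,y,z)\mapsto(B(x,y),\ \mu z+q(x,y)).$$
Here $B$ is linear and conformally symplectic with factor $\mu>0$, and the quadratic form $q$ is determined by $B$. The group of such $B$ preserving the oriented plane $\{y=0\}$ is connected.

So the germ of $\Phi$ is joined to the identity through contact germs fixing $\infty$ and preserving $\Lambda_0$. The Hamiltonian of this path vanishes on $\Lambda_0$. Cutting it off gives a contactomorphism $\Psi$ that preserves $\Lambda_0$ and equals $\Phi$ near $\infty$.

Now $\Phi^{-1}\Psi$ is a compactly supported contactomorphism of $J^1\mathbb R^n$ taking $Z$ to $L$. Let $T_s$ be translation by $s$ in $z$. The Legendrians $T_s\Phi^{-1}\Psi T_{-s}(Z)$ equal $L$ for $s=0$ and $Z$ for large $s$. This is a compactly supported Legendrian isotopy, so $L$ is trivial. ∎

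## 4. A family of discs from $K_{62}(\mathbb Z)$

From now on $p=37$, so $2p-2=72$. Put $I=[-1,1]$ and $P^n=S^{n-1}\cup_pe^n$.

Let $\mathcal D_r=\operatorname{Emb}(D^r,\mathbb R^r)/\operatorname{Diff}(D^r)$ be the space of smooth closed $r$-discs in $\mathbb R^r$, based at the unit disc. A map $E:Y\to\mathcal D_r$ defines a smooth disc bundle over $Y$. Since $\operatorname{Emb}(D^r,\mathbb R^r)\simeq O(r)$, the map is null-homotopic exactly when the bundle is trivial.

Taking the product with $I$ and rounding corners defines a stabilization $\mathcal D_r\to\mathcal D_{r+1}$, with homotopy colimit $\mathcal D_\infty$. We call $E$ *stably trivial* if some $E\times I^l$ is trivial. The space $\mathcal D_r$ is a model for the space of $h$-cobordisms on $D^{r-1}$, with its usual stabilization: both classify $r$-discs with a framing.

We use the following published results.

**(H1) Stability** [Ig]. The map $\mathcal D_r\to\mathcal D_{r+1}$ is $k$-connected if $r-1\ge\max(2k+7,3k+4)$. In particular, $\mathcal D_{216}\to\mathcal D_\infty$ is 70-connected.

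**(H2) Algebraic $K$-theory of spaces** [WJR, Wa1, Wa2]. We have $\mathcal D_\infty\simeq\Omega\mathrm{Wh}^{\mathrm{Diff}}(*)$ and $K(\mathbb S)\simeq QS^0\times\mathrm{Wh}^{\mathrm{Diff}}(*)$. Linearization $K(\mathbb S)\to K(\mathbb Z)$ is a $p$-local isomorphism on $\pi_i$ for $i<2p-3$. The stable stems $\pi_i^s$ have no $p$-torsion in this range. So there is a loop map
$$\Theta:\mathcal D_\infty\to\Omega K(\mathbb Z)$$
that is a $p$-local isomorphism on $\pi_{61}$ and $\pi_{62}$.

**(H3) The Moore spectrum** [Ad, To, Ra]. The spectrum $\mathbb S/p$ is a homotopy commutative and associative ring spectrum. For a spectrum $X$, the groups $\pi_n(X;\mathbb Z/p)=[P^n,\Omega^\infty X]$ form a module over $\pi_*(\mathbb S/p)$, and
$$0\to\pi_n(X)/p\to\pi_n(X;\mathbb Z/p)\xrightarrow{\ \partial\ }\pi_{n-1}(X)[p]\to0$$
is exact. The Bockstein $\beta$, which is $\partial$ followed by reduction, satisfies the Leibniz rule. Let $v=v_1\in\pi_{72}(\mathbb S/p)$. Then:

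- Multiplication by $v$ is precomposition with an Adams map $A:P^{n+72}\to P^n$. This exists as a map of spaces for $n\ge3$ [CN].
- The ring $v^{-1}\pi_*(\mathbb S/p)$ is concentrated in degrees $0$ and $-1$ modulo 72 [Mi].
- The $p$-torsion of $\pi_i^s$ lies in the image of $J$ for $i<2p(p-1)-2$.

**(H4) $K$-theory of the integers** ([We, Theorem VI.10.1], [BM, §2]). Let $i>0$ be even with $(p-1)\nmid i$. Then $K_{2i-1}(\mathbb Z)_{(p)}=0$. The order of $K_{2i-2}(\mathbb Z)_{(p)}$ is the $p$-part of $B_i/i$, where $B_i$ is the Bernoulli number. The map $K(\mathbb Z)^\wedge_p\to L_{K(1)}K(\mathbb Z)$ is an isomorphism on homotopy groups in degrees at least 2. Hence, writing $V_n=K_n(\mathbb Z;\mathbb Z/p)$, multiplication by $v$ is a bijection $V_n\to V_{n+72}$ for $n\ge3$.

**(H5) Bernoulli numbers** [Ke]. The numerator of $B_{32}$ is divisible by 37 exactly once. The numerator of $B_{284}$ is divisible by $37^2$.

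By (H4) and (H5), $K_{62}(\mathbb Z)_{(p)}=\mathbb Z/p$ and $V_{63}=\mathbb Z/p$. Let $\kappa$ generate $V_{63}$. Then $\beta\kappa\ne0$. Put
$$\alpha=\partial(v^3)\in\pi_{215}^s .$$

**Lemma 4.1.** *We have $v^i\alpha\kappa\ne0$ for all $i\ge0$.*

*Proof.* The group $V_{567}\cong\mathbb Z/p$ is generated by $v^7\kappa$ and surjects onto $K_{566}(\mathbb Z)[p]$. So $K_{566}(\mathbb Z)_{(p)}$ is cyclic. Its order is at least $p^2$, since $566=2\cdot284-2$. Its elements of order $p$ are therefore divisible by $p$, which gives
$$0=\beta(v^7\kappa)=7v^6(\beta v)\kappa+v^7\beta\kappa .$$
The last term is nonzero, so $(\beta v)\kappa\ne0$. Finally, $\alpha\kappa=\beta(v^3)\kappa=3v^2(\beta v)\kappa$, and multiplication by $v$ is injective. ∎

By (H3), $\alpha=J(\gamma)$ for some $\gamma\in\pi_{215}(SO)$. For $\nu\ge216$, represent $\gamma$ by a smooth map $S^{215}\to SO(\nu)$. Twist the standard framing of the round sphere $S^{215}\subset\mathbb R^{215+\nu}$ by this map. We obtain a bounded tubular neighbourhood and its collapse map:
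$$\iota:S^{215}\times\mathbb R^\nu\hookrightarrow\mathbb R^{215+\nu},\qquad c:S^{215+\nu}\to S^\nu,\qquad c(\iota(u,b))=b .$$
The stable class of $c$ is $\pm\alpha$.

**Proposition 4.2.** *Let $m=493+72j$ with $j\geq 0$, and let $216\le\nu\le m-217$. There is a based map*
$$D:P^{m-215}=P^{m-215-\nu}\wedge S^\nu\to\mathcal D_{216}$$
*with the following property. For $E=D\circ(1\wedge c):P^m\to\mathcal D_{216}$, none of the families $E\circ A^i$, $i\ge0$, is stably trivial.*

*Proof.* By (H1) and (H2), the class $\kappa\in[P^{62},\Omega K(\mathbb Z)]$ lifts to a map $D_0:P^{62}\to\mathcal D_{216}$. Put $D=D_0\circ A^{j+3}$. Then $\Theta$ sends $E\circ A^i$ to $\pm v^{i+j+3}\alpha\kappa$, which is nonzero by Lemma 4.1. ∎

## 5. Functions with one critical point

Let $E:Y\to\mathcal D_N$ be a family of discs. Put $W_b=E_b\times I^l\times I^k$, with coordinates $\zeta$ on $I^l$ and $\eta$ on $I^k$, and
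$$\partial_+W_b=\partial(E_b\times I^l)\times I^k,\qquad \partial_-W_b=E_b\times I^l\times\partial I^k .$$
A smooth function on $W_b$ is *admissible* if its outward normal derivative is positive on every closed face of $\partial_+W_b$ and negative on every closed face of $\partial_-W_b$. To *stabilize* it is to add new variables $\zeta_i,\eta_i\in I$, together with positive multiples of the terms $\zeta_i^2$ and $-\eta_i^2$.

Call $E$ *simple* if, for some $k$ and $l$, there is a continuous family of admissible functions $f_b$ on $W_b$, each with exactly one critical point, which is nondegenerate. Simplicity is preserved by pullback. It is also preserved by homotopy of $E$, since bundle isomorphisms can be chosen to match outward normals.

**Lemma 5.1.** *Let $m\equiv61\pmod{72}$. If $E:P^m\to\mathcal D_N$ is simple, then $E\circ A^i$ is stably trivial for some $i$.*

*Proof.* The conditions on $f_b$ are open. So we may replace the parameter complex by a regular neighbourhood in a Euclidean space and take all families to be smooth.

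*Step 1: the descending discs.* The downward gradient flow of $f_b$ enters $W_b$ through $\partial_+W_b$ and leaves through $\partial_-W_b$. This remains true when the corners of $E_b\times I^l$ and of $I^k$ are slightly rounded.

Let $\Delta_b$ be the descending disc of the critical point, continued to $\partial_-W_b$. By Morse theory, $W_b$ deformation retracts onto $\partial_-W_b\cup\Delta_b$. So the index is $k$, and the projection
$$\Delta_b/\partial\Delta_b\to I^k/\partial I^k \tag{5.1}$$
is a homotopy equivalence. The $\Delta_b$ form a bundle isomorphic to the disc bundle of the negative eigenbundle of the Hessian. Adding $\zeta^2$ leaves $\Delta_b$ unchanged. Adding $-\eta^2$ replaces it by $\Delta_b\times I$ and suspends (5.1).

*Step 2: the obstructions.* Since $m\equiv1\pmod4$, Bott periodicity gives $[P^m,BO]=0$. After stabilizing, the negative eigenbundle is therefore trivial. So we can parametrize the discs $\Delta_b$ by $D^k$, continuously in $b$, in such a way that (5.1) has degree one.

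The maps (5.1) now define a class $o\in[P^m,SG]$, where $SG\simeq Q_0S^0$ is the space of stable degree-one self-maps of spheres. This class is unchanged by further stabilization. We have $[P^m,SG]\cong\pi_m(\mathbb S/p)$, and $m\not\equiv0,-1\pmod{72}$. By (H3), $o\circ A^i$ is null for some $i$.

Pull everything back along $A^i$ to $Y=P^{m+72i}$. Add negative squares until $k\gg\dim Y$. Then add positive squares until $r:=N+l\gg k$. After rounding corners,
$$W_b=E'_b\times D^k\subset S^r\times D^k,$$
where $E'_b\subset\mathbb R^r\subset S^r$ is the $l$-fold stabilization of $E\circ A^i$. We must show that $E'$ is trivial.

*Step 3: unknotting.* The discs $\Delta_b$ form a family of neat embeddings
$$(D^k,S^{k-1})\to(S^r\times D^k,\ S^r\times S^{k-1}).$$
The $S^r$-component of this family is null-homotopic, since $\dim Y<r$. The $D^k$-component is homotopic, through maps of pairs, to the constant family $\mathrm{id}_{D^k}$, because its class in $[Y,SG]$ vanishes and $k\gg\dim Y$.

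Since $r\gg k+\dim Y$, general position turns this homotopy into an isotopy of families of neat embeddings. By isotopy extension, the complements of tubular neighbourhoods of the $\Delta_b$ form a trivial bundle with fibre $D^r\times D^k$.

*Step 4: the complement.* Let $C_b=S^r\setminus\operatorname{int}E'_b$. This is a disc by the disc theorem. Choose thin tubular neighbourhoods $T_b$ of $\Delta_b$ that the downward flow enters transversally.

Every trajectory in $W_b\setminus\operatorname{int}T_b$ starts on $\partial_+W_b$ and reaches $\partial_-W_b\cup\partial T_b$ in finite time. So $W_b\setminus\operatorname{int}T_b$ is a collar on $\partial_+W_b=\partial C_b\times D^k$. Equivalently, $-f_b$ presents $W_b$ as a collar with one handle attached, whose cocore is $\Delta_b$.

Thus $(S^r\times D^k)\setminus\operatorname{int}T_b$ is $C_b\times D^k$ with a collar attached. By Step 3, the bundle $C\times D^k$, with corners rounded, is trivial.

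Choose a section of $\operatorname{int}E'$. As a map $Y\to S^r$ it is null-homotopic. After a family of rotations it is constant, so we may view $C$ as a family in $\mathcal D_r$. This family is stably trivial and $r\gg\dim Y$, so it is null-homotopic by (H1). By isotopy extension, its complement $E'$ is a trivial bundle. ∎

Since $493\equiv61\pmod{72}$, we obtain:

**Corollary 5.2.** *The family $E$ of Proposition 4.2 is not simple.*

## 6. Generating functions

Let $E$ be a smooth family of discs over a manifold $B$, and let $W=E\times I^l\times I^k$. A *generating function* for $L\subset J^1B$ will mean a smooth function $F(x,w)$ on $W$ such that:

- $F$ is admissible on each fibre;
- the equation $\partial_wF=0$ is cut out transversally;
- the map $(x,w)\mapsto(x,\partial_xF,F)$ takes its solution set diffeomorphically onto $L$.

If $F$ generates $Z$, then the critical set projects diffeomorphically to $B$. So each fibre has exactly one critical point, and it is nondegenerate. A smooth family of generating functions, viewed as a single function, generates the trace.

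### Persistence

The next lemma is the theorem of Chekanov [Che] and Chaperon [Cha]. We include the proof to check our boundary and support conditions.

**Lemma 6.1.** *Let $F$ generate $L\subset J^1B$. Let $U\subset B$ be an open set diffeomorphic to $\mathbb R^d$, and let $\phi_s$ be a contact isotopy compactly supported in $J^1U$. There is a smooth path of generating functions from a stabilization of $F$ to a generating function of $\phi_1(L)$. The path is constant outside a compact subset of $U$.*

*Proof.* By subdividing, assume that $\phi_s$ is $C^1$-close to the identity. Trivialize $E$ over $U=\mathbb R^d$, matching outward normals. Let $\Gamma\subset U$ be the projection of the support of the isotopy. Choose a compactly supported function $\chi$ equal to 1 near $\Gamma$.

Put $\tilde F(x,w)=F(\varrho(x),w)$, where $\varrho:\mathbb R^d\to\mathbb R^d$ is compactly supported and is the identity near $\operatorname{supp}\chi$. Then $\partial_x\tilde F$ is bounded.

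Introduce fibre variables $a,y\in\mathbb R^d$. With $a=\zeta+\eta$ and $y=\eta-\zeta$, we have $-\langle y,a\rangle=|\zeta|^2-|\eta|^2$. Away from $\operatorname{supp}\chi$ we keep the function $F-\langle y,a\rangle$. Near $\operatorname{supp}\chi$ we first follow the path
$$\tilde F(x+\theta\chi(x)a,w)-\langle y,a\rangle,\qquad0\le\theta\le1. \tag{6.1}$$
Its critical equations reduce to $a=0$, $y=\theta\chi\,\partial_xF$ and $\partial_wF=0$. So each of these functions generates $L$.

Next, use coordinates $(x',y,\hat z)$ on the source of $\phi_s$, where $\hat z=z-\langle y,x'\rangle$. The contact form is $d\hat z+x'\,dy$. Let $x$ be the base coordinate of the image under $\phi_s$. By $C^1$-smallness, $(x,y,\hat z)$ are also global coordinates on the source. In these coordinates write $x'=X_s$ and $\phi_s=(x,Y_s,S_s)$. The contact condition
$$dS_s-Y_s\,dx=\mu\,(d\hat z+X_s\,dy),\qquad\mu>0,$$
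says that $\partial_xS_s=Y_s$, $\partial_{\hat z}S_s=\mu$ and $\partial_yS_s=\mu X_s$.

Where $\chi=1$, put $x'=x+a$ and define
$$F_s(x,w,a,y)=S_s\bigl(x,\ y,\ \tilde F(x',w)-\langle y,x'\rangle\bigr). \tag{6.2}$$
If $s=0$ or $x\notin\Gamma$, then $S_s=\hat z+\langle y,x\rangle$, and (6.2) equals (6.1) with $\theta=1$. So the formulas fit together. The fibre derivatives are
$$\partial_wF_s=\mu\,\partial_w\tilde F,\qquad \partial_aF_s=\mu(\partial_x\tilde F-y),\qquad \partial_yF_s=\mu(X_s-x').$$

At a critical point, $x'=X_s\in\{x\}\cup\Gamma$, so $\tilde F=F$ near $x'$. The first two equations say that $(x',w)$ is fibre-critical for $F$ and gives the point $(x',y,F(x',w))\in L$. They are cut out transversally. The third equation has a unique solution $x$, and it is transverse. The resulting 1-jet is $(x,Y_s,S_s)=\phi_s(x',y,F(x',w))$. So $F_s$ generates $\phi_s(L)$.

It remains to check admissibility. In (6.1) and (6.2), the $w$-derivative is a positive multiple of that of $F$ at some base point, so the old boundary conditions persist. The $(\zeta,\eta)$-gradient is a positive multiple of $(2\zeta,-2\eta)+O(1)$, uniformly, because $\partial_x\tilde F$ and $X_s-x$ are bounded. A large cube in $(\zeta,\eta)$ therefore contains all critical points and satisfies the new boundary conditions. Rescale it to $I^{2d}$. ∎

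### From discs to long Legendrians

Take $\iota$ and $c$ from §4, and put $e=215+\nu$. Let $D_{t,b}\in\mathcal D_{216}$ be a smooth family over $T\times\mathbb R^\nu$ that equals the unit disc outside a compact set. Choose a compactly supported $\chi:T\times\mathbb R^\nu\to[0,1]$ equal to 1 near that set.

For small $\epsilon>0$, let $E_{t,x}$ be the closed $2\epsilon$-neighbourhood of $D_{t,c(x)}$, where $x\in\mathbb R^e$ and $D_{t,\infty}$ is the unit disc. This family is homotopic to $D_{t,c(x)}$.

Choose a smooth convex function $h$ on $[0,2\epsilon]$ that vanishes near 0 and has $h'(\epsilon)=1$ and $h''(\epsilon)>0$. For $x=\iota(u,b)$ and $\chi=\chi(t,b)$, define on $E_{t,x}$
$$F_t(x,w)=\chi\cdot\bigl(h(\operatorname{dist}(w,D_{t,b}))-\langle u,w\rangle\bigr)+(1-\chi)|w|^2-\omega(\chi). \tag{6.3}$$
Here $\omega(\chi)$ is the minimum of the sum of the other terms when $D_{t,b}$ is replaced by the unit disc. By symmetry it does not depend on $u$. Outside the image of $\iota$, put $F_t=|w|^2$.

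**Lemma 6.2.** *The functions $F_t$ generate a smooth family of long Legendrians in $J^1\mathbb R^e$. Outside a compact subset of $T\times\mathbb R^e$ we have $F_t=|w|^2$.*

*Proof.* The functions are admissible, because $h'(2\epsilon)>1=|u|$ and $\chi<1$ only where the disc is the unit disc.

Suppose first that $D_{t,b}$ is the unit disc. If $\chi<1$, then (6.3) has positive definite Hessian in $w$. If $\chi=1$, its only critical point is $(1+\epsilon)u$, a nondegenerate minimum. So $\omega$ is smooth, and there is one nondegenerate critical point, with value 0. Over this region $F_t$ generates $Z$.

Now consider the interior of $\{\chi=1\}$, and fix $(t,b)$. Let $\Sigma$ be the hypersurface at distance $\epsilon$ from $D_{t,b}$, with outward unit normal $\mathbf n$. The critical equation says that $w\in\Sigma$ and $u=\mathbf n(w)$. It is cut out transversally: varying $u$ gives $u^\perp$, and varying $w$ along $u$ gives $h''(\epsilon)u$.

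The corresponding point of $J^1S^{215}$ is
$$\bigl(u,\ -(w-\langle u,w\rangle u),\ \text{const}-\langle u,w\rangle\bigr),$$
which determines $w$. So for each $(t,b)$ we obtain an embedded Legendrian in $J^1S^{215}$. Over this region $F_t$ generates their trace in $b$, which is embedded. ∎

## 7. Proofs of Theorems B and C

### Proof of Theorem B

Let $m=493+72j$. By Lemmas 3.1 and 3.2, it suffices to find a nontrivial spun Legendrian in $J^1\mathbb R^{m-1}$ or in $J^1\mathbb R^m$. Suppose that all spun Legendrians in these two spaces are trivial. We will contradict Corollary 5.2.

Take $\nu=m-217$, so that $e=m-2$ and $P^m=P^2\wedge S^e$. Build $P^2$ from the circle $\mathbb R/\mathbb Z$ and the rectangle $[-1,1]\times[0,p]$, with coordinates $(s,t)$. The side $s=-1$ is attached by $t\mapsto t\bmod1$, and the other sides go to the base point. Apart from the base point, the cells of $P^m$ are
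$$U'=(0,1)\times\mathbb R^e\cong\mathbb R^{m-1},\qquad U''=(-1,1)\times(0,p)\times\mathbb R^e\cong\mathbb R^m,$$
identified with Euclidean spaces by product diffeomorphisms.

Represent the map $D:P^2\wedge S^\nu\to\mathcal D_{216}$ of Proposition 4.2 by a family that is smooth on the rectangle, independent of $s$ for $s\le\frac12$, and equal to the unit disc near the base point. Choose $\chi$ vanishing near the base point, and both independent of $s$ and 1-periodic in $t$ for $s\le\frac14$.

Lemma 6.2 gives functions on a disc family over $P^m$ that is homotopic to $E$. They consist of:

- a generating function $F$ over $U'$ of a spun Legendrian $L'$;
- a path $G_s$, $-1\le s\le1$, of generating functions of long Legendrians over $(0,p)\times\mathbb R^e$.

For $s\le\frac14$, the function $G_s$ is the $p$-fold repetition $F^{\#p}$ of $F$ in the $t$-direction. For $s$ near 1 it is $|w|^2$.

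By assumption $L'$ is trivial. Lemma 6.1 gives a path $F_s$, $-1\le s\le0$, of generating functions over $U'$ such that $F_0$ is a stabilization of $F$ and $F_{-1}$ generates $Z$. The path is constant outside a compact subset of $U'$, and we make it constant in $s$ near its ends. Stabilize $G_s$ in the same way, and set
$$H_s=\begin{cases}F_s^{\#p},&s\le0,\\ G_s,&s\ge0.\end{cases}$$

The $H_s$ generate a loop of long Legendrians based at $Z$. So $H$, as a function over $U''$, generates a spun Legendrian $L''$. By assumption $L''$ is trivial too. Lemma 6.1 gives a generating function $H'$ of $Z$ over $U''$ that agrees with a stabilization of $H$ outside a compact subset of $U''$.

Hence $H'$ and the corresponding stabilization of $F_{-1}$ fit together to a continuous family of admissible functions over all of $P^m$. Each has exactly one critical point, and it is nondegenerate. So $E$ is simple, contradicting Corollary 5.2. ∎

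### Proof of Theorem C

Take $m=493$ and $\nu=274$. Then $e=489$, and $D$ is defined on $P^3\wedge S^1\wedge S^{274}$.

Since $n-490\ge7$, the complex $P^3$ embeds in $\mathbb R^{n-490}$. Let $X$ be the double of a regular neighbourhood of it, with a small open ball removed. The double retracts onto $P^3$. So there is a map $g:X\to P^3$ that sends a neighbourhood of $\partial X$ to the base point and has a homotopy section sending the base point into $\partial X$. Define the closed connected $n$-manifold
$$Q=(X\times S^{490})\cup(\partial X\times D^{491}).$$

The map $g$ induces a map $Q\to P^3\wedge S^{490}=P^{493}$, which also has a homotopy section. Indeed, the section of $g$ gives a map to $Q$ from
$$(P^3\times S^{490})\cup(*\times D^{491})\simeq P^3\wedge S^{490}_+\simeq P^3\vee P^{493}.$$
The last equivalence holds because $P^3$ is a suspension.

Pull $D$ back by $g$, smooth it, and apply Lemma 6.2 with $T=\operatorname{int}X\times\mathbb R$. The trace is a long Legendrian over $\operatorname{int}X\times\mathbb R^{490}\subset Q$. Extend it by the zero section to $L\subset J^1Q$, and extend its generating function by $|w|^2$. Up to homotopy, the underlying disc family is the pullback of $E$ along $Q\to P^{493}$.

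By Lemma 3.1, $L=\varphi(Z)$ for a contact homeomorphism $\varphi$ of the required kind.

Suppose that $L$ is Legendrian isotopic to $Z$. By isotopy extension and fragmentation [Ba], $L$ is carried to $Z$ by finitely many contact isotopies, each compactly supported over a chart of $Q$. Repeated use of Lemma 6.1 shows that the disc family over $Q$ is simple. Pulling back along the homotopy section shows that $E$ is simple, contradicting Corollary 5.2. ∎
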